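\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\inv}{^{-1}}
\newcommand{\nsub}{\trianglelefteq}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\numberwithin{equation}{section}

\title{Representations of solvable groups generate C*-algebras that satisfy the UCT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
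\begin{abstract}
We prove that every unitary representation of a countable solvable group generates a C*-algebra satisfying the universal coefficient theorem (UCT). The same holds for every subquotient of the crossed product of a separable type I C*-algebra by a countable virtually solvable group. A simple C*-algebra generated by such a group is therefore classifiable as soon as it is $\mathcal Z$-stable. In the other direction, one finitely generated solvable group gives rise to all UCT Kirchberg algebras.
\end{abstract}
\maketitle

\section{Introduction}
This paper removes the universal coefficient theorem (UCT) of Rosenberg and Schochet \cite{RS} as an obstacle to classifying C*-algebras generated by solvable groups. We prove that if $G$ is a countable virtually solvable group and $\pi$ is any unitary representation of $G$, then the C*-algebra $C^*_\pi(G)$ generated by $\pi(G)$ satisfies the UCT. There is no restriction on the derived length or the rank of $G$, and $\pi$ need not be irreducible.

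The algebra $C^*_\pi(G)$ is a quotient of $C^*(G)$, which satisfies the UCT for every countable amenable group \cite{HK,Tu}. The difficulty lies in passing to quotients. If the UCT always passed to quotients of nuclear C*-algebras, then all separable nuclear C*-algebras would satisfy it (see the discussion of \cite[Problem II]{STW}).

Eckhardt and Gillaspy \cite{EG} treated irreducible representations of finitely generated nilpotent groups by writing $C^*_\pi(G)$ as an iterated crossed product by $\Z$. With McKenney \cite[Question 7.2]{EGM} they asked about virtually nilpotent groups, where crossed products by finite groups intervene. These are a serious matter, since permanence under them is again equivalent to the general UCT problem \cite{BS}. Eckhardt \cite{E} settled the finitely generated virtually nilpotent case, and Moradi \cite{Mo} recently obtained the UCT for certain tracial quotients of amenable group C*-algebras. These arguments use a trace to recognize the algebra as a twisted crossed product, or a summand of one. For a general solvable group a primitive quotient may have no faithful trace, and no description of the primitive ideals is available to take its place.

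Our main result, Theorem \ref{thm:main}, covers all subquotients of $D\rtimes G$, where $D$ is separable and type I. Working with all subquotients at once lets us cut the spectrum into countably many locally closed pieces and climb the derived series. At each stage the ideals that are invariant under a dual action are handled by the Baum--Connes machinery. Other ideals occur only when some group elements are, on an ideal, almost contained in the C*-algebra of a smaller subgroup. Lemma \ref{lem:descent} pushes such elements one step down the derived series. Lemma \ref{lem:slices} then assembles the algebra from crossed products by finitely generated virtually abelian groups. These two lemmas are the heart of the paper, and they require no chain condition on subgroups.

Several older ideas are used along the way. Lemma \ref{lem:descent} is in the spirit of Zalesskii's intersection theorems and of the study of X-inner automorphisms of group rings \cite{Pa,MP}. It uses the local multiplier algebra \cite{Pe} and a category argument of the kind found in \cite{Ki}. Lemma \ref{lem:jordan} is a relative of Jordan's theorem on finite linear groups.

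We finish with a converse, Theorem \ref{thm:kirchberg}. For the group $\Gamma=\Z^8\wr((\Z/2)\wr\Z)$, a Kirchberg algebra satisfies the UCT if and only if its stabilization is an ideal of $C^*_\pi(\Gamma)$ for some irreducible representation $\pi$.

\section{UCT lemmas}\label{sec:uct}
Until Theorem \ref{thm:main}, $G$ is a \textbf{countable virtually solvable group} acting on a \textbf{unital separable type I C*-algebra} $D$. Unitary representations correspond to $D=\C$. We refer to \cite{Di} for representation theory and to \cite{Bl} for the UCT.

For $L\leq G$ put $A_L=D\rtimes L\subseteq A_G$, and view the elements of $L$ as unitaries in $A_L$. A \emph{representation of $L$} means a unital representation $\pi$ of $A_L$. For $K\leq L$ we write $\pi|_K$ for its restriction to $A_K$, and $C^*_\pi(K)=\pi(A_K)$. We say that $\pi$ has \emph{finite length over $K$} if $\pi|_K$ is a finite direct sum of irreducible representations, called its \emph{components}. We often use that an irreducible representation of a C*-subalgebra is contained in the restriction of an irreducible representation of the larger algebra.

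Let $\Irr(L)$ be the spectrum of $A_L$. It is second countable. Each locally closed set $Y\subseteq\Irr(L)$ is the spectrum of a subquotient $A(Y)$ of $A_L$, and so is a Baire space. If $K\nsub L$, then $L$ acts on $\Irr(K)$ by $(g\sigma)(a)=\sigma(g\inv ag)$. Let $Z\subseteq\Irr(K)$ be invariant and locally closed. Write $A(Z)=I/J$ with $I,J$ invariant ideals of $A_K$, and set
\begin{equation*}
Z^L=\{\pi\in\Irr(L):\pi(J)=0,\ \pi(I)\neq0\}.
\end{equation*}
An invariant ideal acts in an irreducible representation of $L$ either as zero or nondegenerately. Hence $Z^L$ depends only on $Z$, the operation $Z\mapsto Z^L$ respects finite intersections, and $(Z^M)^L=Z^L$ for $K\leq M\nsub L$. The set $Z^L$ is locally closed, and $A(Z^L)$ is a twisted crossed product of $A(Z)$ by $L/K$.

Let $\cN$ be the class of separable nuclear C*-algebras satisfying the UCT. It contains the separable type I algebras and is closed under Morita equivalence, countable inductive limits and direct summands. If two terms of an extension lie in $\cN$, then so does the third.

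\begin{definition}
A C*-algebra is \textbf{good} if all of its subquotients lie in $\cN$. A locally closed set $Y\subseteq \Irr(L)$ is good if $A(Y)$ is good. A subset of $\Irr(L)$ is \textbf{tame} if it is covered by countably many good sets.
\end{definition}

Goodness passes to subquotients, Morita equivalent algebras, extensions and closures of increasing unions of sequences of subalgebras. For the last assertion, note that a subquotient $I/J$ of $\overline{\bigcup B_n}$ is the inductive limit of the algebras $(I\cap B_n)/(J\cap B_n)$.

\begin{lemma}\label{lem:BC}
Let $K\nsub L$ and let $Z\subseteq\Irr(K)$ be invariant and locally closed. If $A(Z^{L'})\in\cN$ whenever $K\leq L'\leq L$ and $L'/K$ is finite, then $A(Z^L)\in\cN$.
\end{lemma}
\begin{proof}
By \cite{HK} and \cite[Corollary 9.4]{MN}, the crossed product of a separable C*-algebra by a countable amenable group satisfies the UCT if the crossed products by all finite subgroups do. This extends to twisted actions by the stabilization trick of \cite{PR}.
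\end{proof}

\begin{lemma}\label{lem:baire}
Let $K\nsub L$, let $X\subseteq\Irr(K)$ be invariant and locally closed, and let $Y\subseteq X^L$ be locally closed. Suppose $X$ is a countable union of invariant locally closed sets $X_n$ such that $A(Y\cap Z^L)\in\cN$ for every invariant locally closed $Z\subseteq X_n$. Then $A(Y)\in\cN$. In particular, tame locally closed sets are good.
\end{lemma}
\begin{proof}
Consider the invariant relatively open sets $U\subseteq X$ with $A(Y\cap U^L)\in\cN$. The union of a chain of such sets is the union of a countable subchain, so there is a maximal one, $U$. Suppose $U\neq X$. Some $X_n\setminus U$ is somewhere dense in the Baire space $X\setminus U$. Being locally closed, it has nonempty interior $Z$ in $X\setminus U$. Then $U\cup Z$ is invariant and open in $X$, and $A(Y\cap(U\cup Z)^L)$ is an extension of two algebras in $\cN$. This contradicts maximality. For the last statement take $K=L$ and $X=Y$.
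\end{proof}

For the rest of this section $K\nsub L$ has finite index. By Clifford theory, restriction and induction preserve finite length, and the components of $\pi|_K$ form one $L$-orbit when $\pi\in\Irr(L)$. For $\sigma\in\Irr(K)$ put
\begin{equation*}
F_\sigma=\Big\{\pi\in\Irr(L):\ker(\pi|_K)=\bigcap_{g\in L}\ker(g\sigma)\Big\}.
\end{equation*}
Lorenz and Passman \cite{LP} proved that in a crossed product of a ring by a finite group, the prime ideals with a given intersection with the coefficient ring are finite in number and pairwise incomparable. Since $A_L$ is an algebraic crossed product of $A_K$ by $L/K$, we have the following.

\begin{lemma}\label{lem:LP}
The members of $F_\sigma$ have only finitely many kernels, and none of these properly contains another.
\end{lemma}

\begin{lemma}\label{lem:finite}
Let $X\subseteq\Irr(K)$ be invariant and locally closed. If $A(Z^L)\in\cN$ for every invariant locally closed $Z\subseteq X$, then $X^L$ is good.
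\end{lemma}
\begin{proof}
For $V\subseteq X^L$ put $p(V)=\{\sigma\in X:F_\sigma\cap V\neq\emptyset\}$. Let $I$ be an ideal of $A_L$ and let $E:A_L\to A_K$ be the conditional expectation. Some member of $F_\sigma$ kills $I$ if and only if $\sigma(I\cap A_K)=0$. All members kill $I$ if and only if $\Ind\sigma$ does, that is, if and only if $\sigma(E(I))=0$. So $p$ takes closed sets to closed sets and open sets to open sets.

It suffices to show that $A(Y)\in\cN$ for $Y$ open in $X^L$. Fix a countable base of $X^L$. For each finite union $U$ of basic sets, the set
\begin{equation*}
X_U=X\setminus\big(p(U\cap Y)\cup p(X^L\setminus(U\cup Y))\big)
\end{equation*}
is invariant and locally closed. It consists of those $\sigma$ with $F_\sigma\cap U=F_\sigma\setminus Y$, so by Lemma \ref{lem:LP} the sets $X_U$ cover $X$. If $Z\subseteq X_U$ is invariant and locally closed, then $Z^L=\bigcup_{\sigma\in Z}F_\sigma$, and so $Y\cap Z^L$ is open and closed in $Z^L$. Thus $A(Y\cap Z^L)$ is a direct summand of $A(Z^L)$. Now apply Lemma \ref{lem:baire}.
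\end{proof}

For $K\leq L'\leq L$, call $\pi'\in\Irr(L')$ \emph{homogeneous over $K$} if all components of $\pi'|_K$ have the same kernel.

\begin{lemma}\label{lem:homog}
Let $\Sigma\subseteq\Irr(L)$. Suppose that for each $K\leq L'\leq L$, the set of $\pi'\in\Irr(L')$ that are homogeneous over $K$ and satisfy $\Ind_{L'}^L\pi'\in\Sigma$ is tame. Then $\Sigma$ is tame.
\end{lemma}
\begin{proof}
Let $\pi\in\Sigma$, let $\sigma$ be a component of $\pi|_K$, and let $L'$ be the stabilizer of $\ker\sigma$. Then $\pi=\Ind_{L'}^L\pi'$, where $\pi'$ is homogeneous over $K$ and $\pi'|_K$ contains $\sigma$. The finitely many translates of $\ker\sigma$ are pairwise incomparable. So a fixed countable base of $\Irr(K)$ has a member that contains $\sigma$ and no $g\sigma$ with $g\notin L'$. Let $U$ be the intersection of its $L'$-translates, and put $Z=U\setminus\bigcup_{g\notin L'}gU$. Then $\pi'\in Z^{L'}$.

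The set $LZ$ consists of the points lying in exactly one of the sets $gU$, $g\in L/L'$. It is therefore locally closed, and it is the disjoint union of the relatively open sets $gZ$. By the imprimitivity theorem, induction $Z^{L'}\to(LZ)^L$ is a homeomorphism implemented by a Morita equivalence, so it preserves tameness. Only countably many pairs $(L',Z)$ occur.
\end{proof}

\section{Solvable lemmas}\label{sec:solv}
This section contains the representation theory that we need. The UCT plays no role in it.

\begin{definition}
Unitaries $u_1,\ldots,u_r\in B(\cH)$ are \textbf{absorbed} by a C*-algebra $C\subseteq B(\cH)$ if there are $y,c_1,\ldots,c_r\in C$ with $\|y\|>1$ and $\|u_iy-c_i\|<1/5$ for all $i$.
\end{definition}

If $K\nsub N$ and $N/K$ is abelian, then each character $\chi$ of $N/K$ gives an automorphism $\theta_\chi$ of $A_N$, with $\theta_\chi(an)=\chi(n)an$ for $a\in A_K$ and $n\in N$. An ideal invariant under this dual action is generated by its intersection with $A_K$. Part (a) of the next lemma is a standard consequence of duality (compare \cite{GL}), and we include the short proof.

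\begin{lemma}\label{lem:abelian}
Let $K\nsub N$ with $N/K$ abelian, and let $\pi\in\Irr(N)$. Let $T$ be the compact group of characters $\chi$ of $N/K$ with $\theta_\chi(\ker\pi)=\ker\pi$, and let $R=\{n\in N:\chi(n)=1\text{ for all }\chi\in T\}$.
\begin{enumerate}
\item[(a)] Every nonzero ideal of $C^*_\pi(N)$ has nonzero intersection with $C^*_\pi(K)$.
\item[(b)] Unitaries that are absorbed by $C^*_\pi(R)$ are absorbed by $C^*_\pi(K)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We start with two remarks about a continuous action $\theta$ of a compact group on a unital C*-algebra, an ideal $I$ and a primitive ideal $P$. First, if $\bigcap_\chi\theta_\chi(I)\subseteq P$, then $\theta_\chi(I)\subseteq P$ for some $\chi$. Indeed, the states that kill some $\theta_\chi(I)$ form a compact set, which by \cite[3.4.1]{Di} contains every pure state killing the intersection. Second, $\theta_\chi(P)\subseteq P$ forces equality, because $\chi\inv$ is a limit of positive powers of $\chi$.

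(a) Let $I\supseteq P=\ker\pi$ satisfy $I\cap A_K\subseteq P$. The ideal $\bigcap_\chi\theta_\chi(I)$, taken over all characters of $N/K$, is invariant and so lies in $P$. Thus $\theta_\chi(P)\subseteq\theta_\chi(I)\subseteq P$ for some $\chi$, and $I=P$.

(b) Put $B=C^*_\pi(N)$ and $C=C^*_\pi(K)$. Since $\pi$ is irreducible, any two nonempty $N$-invariant open subsets of $\widehat C$ meet. So some $\sigma\in\widehat C$ has a dense orbit. Let $N_\sigma$ be its stabilizer. Fix unitaries $v_n$ on $\cH_\sigma$ that implement conjugation by $n\in N_\sigma$ and satisfy $v_{kn}=\sigma(k)v_n$ for $k\in K$.

Let $\rho$ be any irreducible representation of $B$ whose restriction contains $\sigma$. It is faithful on $C$, and hence on $B$ by (a). We use Mackey's description of $\rho$. The $\sigma$-isotypic subspace has the form $\cH_\sigma\otimes\cH_\tau$, and $n\in N_\sigma$ acts on it as $v_n\otimes\tau(n)$. Here $\tau$ is an irreducible representation of a twisted group algebra $C^*(N_\sigma/K,\omega)$, where $\omega$ does not depend on $\rho$. The representation $\rho$ is induced from this representation of $N_\sigma$.

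Let $(\rho',\tau')$ be a second such pair, possibly equal to the first, and let $\chi$ be a character of $N/K$. If $\chi\tau$ and $\tau'$ have the same kernel, then so do $\rho\circ\theta_\chi$ and $\rho'$, and therefore $\chi\in T$. We apply this three times to a given $r\in R$.
\begin{itemize}
\item Every character that is trivial on $N_\sigma$ lies in $T$. So $r\in N_\sigma$.
\item For $m\in N_\sigma$, conjugating $\tau$ by $\tau(m)$ multiplies it by a character, and any extension of this character to $N/K$ lies in $T$. So $\tau(r)$ commutes with every $\tau(m)$ and is a scalar.
\item The dual action on $C^*(N_\sigma/K,\omega)$ has no nontrivial invariant ideals, so by the opening remarks it is transitive on primitive ideals. Thus some $\chi\tau$ has the same kernel as $\tau'$, and $\tau'(r)=\chi(r)\tau(r)=\tau(r)$.
\end{itemize}
Consequently $\sigma$ extends to a representation $\widetilde\sigma$ of $C^*_\pi(R)$ on $\cH_\sigma$ such that, in every $\rho$ as above, $C^*_\pi(R)$ acts on the $\sigma$-isotypic subspace as $\widetilde\sigma\otimes1$. The translates of $\widetilde\sigma$ are jointly faithful because $\rho$ is faithful.

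Now let $y,c_i\in C^*_\pi(R)$ witness the absorption of $u_1,\ldots,u_r$. After translating $\sigma$ and $\widetilde\sigma$, there is a unit vector $\xi$ with $\|\widetilde\sigma(y)\xi\|>1$. By Kadison's transitivity theorem choose $y',c_i'\in C$ with $\sigma(y')\xi=\widetilde\sigma(y)\xi$ and $\sigma(c_i')\xi=\widetilde\sigma(c_i)\xi$. Let $\phi$ be the pure state of $C$ given by $\xi$. As $C$ is separable, it contains a positive contraction $h$ such that $\phi$ is the only state taking the value $1$ at $h$.

Let $d$ be one of $y-y'$, $c_i-c_i'$. A pure state of $B$ extending $\phi$ is given by a vector $\xi\otimes\eta$ in some $\rho$, so it kills $d^*d$. The extensions of $\phi$ form a closed face, so they all kill $d^*d$. This means that $dp=0$, where $p=\lim h^k\in B^{**}$. Dini's theorem on the state space of $B$ gives $\|dh^{2k}d^*\|\to0$. Since $\sigma(h)\xi=\xi$, the elements $y'h^k$ and $c_i'h^k$ witness absorption by $C$ for large $k$.
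\end{proof}

\begin{lemma}\label{lem:jordan}
A solvable group $U$ generated by unitaries $x$ with $\|x-1\|<1/2$ is abelian.
\end{lemma}
\begin{proof}
We may assume that $U$ acts irreducibly, and must show that $U\subseteq\T$. If not, let $V/\T$ be the last nontrivial term of the derived series of $\T U/\T$. Let $x$ be one of the generators and $v\in V$. Then $w=xvx\inv v\inv$ lies in $V$ and $\|w-1\|<1$. Conjugation by an element of $V$ multiplies $w$ by a scalar, and no nontrivial rotation preserves the spectrum of $w$. So $w$ is central in $V$. Hence $w^k=xv^kx\inv v^{-k}$ and $\|w^k-1\|<1$ for all $k$, which gives $w=1$. Thus $V$ commutes with $U$ and $V=\T$, a contradiction.
\end{proof}

\begin{definition}\label{def:S}
Let $K\leq L_1$ be normal subgroups of $L$ with $L_1/K$ solvable. Let $\Pi$ be a representation of $L$ and put $C=C^*_\Pi(K)$. For $\sigma\in\widehat C$, let $S_\sigma$ be the group generated by all $s\in L_1$ for which there are $y,c\in C$ with
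\begin{equation}\label{eq:near}
\|\sigma(y)\|>1\quad\text{and}\quad\|\Pi(s)y-c\|\leq1/5.
\end{equation}
\end{definition}

Clearly $K\leq S_\sigma$. For $g\in L$ we have $S_{g\sigma}=gS_\sigma g\inv$, and the set $\{\sigma:g\in S_\sigma\}$ is open in $\widehat C$.

\begin{lemma}\label{lem:irreducible}
In the setting of Definition \ref{def:S}, the following hold.
\begin{enumerate}
\item[(a)] The group $S_\sigma$ fixes $\sigma$.
\item[(b)] Let $W\subseteq\widehat C$ be locally closed, and suppose $K\leq M\leq S_\sigma$ for all $\sigma\in W$. If $\rho\in W^M$ factors through $C^*_\Pi(M)$, then $\rho|_K$ is irreducible.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $s,y,c$ satisfy (\ref{eq:near}). Take a representation of $C^*_\Pi(L)$ whose restriction contains $\sigma$, and a unit vector $\xi\in\cH_\sigma$ with $\|y\xi\|>1$. The vector $sy\xi$ is $s\sigma$-isotypic, has norm greater than $1$, and lies within $1/5$ of the $\sigma$-isotypic vector $c\xi$. So the two isotypic subspaces are not orthogonal, and $s\sigma=\sigma$.

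(b) By (a) every ideal of $A(W)$ is $M$-invariant, so it acts in $\rho$ as zero or nondegenerately. The kernel of this representation of $A(W)$ is therefore prime, and by separability it is the kernel of some $\sigma\in W$. Hence every ideal $J$ of $C$ with $\sigma(J)\neq0$ acts nondegenerately in $\rho$.

Choose an irreducible representation $\rho'$ of $C^*_\Pi(S_\sigma)$ whose restriction contains $\rho$. The $S_\sigma$-translates of $\cH_\rho$ span a dense subspace, and $S_\sigma$ fixes $\sigma$. So each such $J$ also acts nondegenerately in $\rho'$. We suppress $\rho'$ from the notation. It suffices to show that the commutant $C'$ is trivial. The group $S_\sigma/K$ acts on $C'$ by conjugation and fixes only the scalars.

Let $s,y,c$ satisfy (\ref{eq:near}), let $x\in C'$ be a contraction, and put $x_1=s\inv xs-x\in C'$. Since $x$ commutes with $y$ and $c$, we have $\|x_1y\|=\|xsy-syx\|\leq2/5$. Let $e$ be the spectral projection of $yy^*$ for $(1,\infty)$. Its central support in $C''$ is $1$, because $\sigma$ does not kill $(yy^*-1)_+$. Hence
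\begin{equation*}
\|x_1\|=\|x_1e\|\leq\|x_1y\|\leq2/5.
\end{equation*}
By Kadison and Ringrose \cite{KR}, an automorphism of a von Neumann algebra at distance $\delta<2$ from the identity is implemented by a unitary in the algebra with spectrum in $\{\operatorname{Re}z\geq(1-\delta^2/4)^{1/2}\}$. So $s$ acts on $C'$ as conjugation by a unitary $u_s\in C'$ with $\|u_s-1\|<1/2$.

The group generated by the $u_s$ is a central extension of a quotient of $S_\sigma/K$. It is solvable, and hence abelian by Lemma \ref{lem:jordan}. Thus each $u_s$ is fixed by $S_\sigma$ and is a scalar. So the action on $C'$ is trivial, and $C'=\C$.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $K\leq N$ be normal subgroups of $L$, with $N/K$ abelian and $L/N$ finitely generated and solvable. Let $\pi\in\Irr(L)$ be irreducible on $N$. Suppose that every irreducible representation of $L$ with the same kernel as $\pi$ has finite length over $N$.

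Then there is a finite index subgroup $L_*\leq L$ containing $N$ with the following property. For any $g_1,\ldots,g_r\in L_*$ there are $s_i\in Ng_i$ such that $\pi(s_1),\ldots,\pi(s_r)$ are absorbed by $C^*_\pi(K)$.
\end{lemma}
\begin{proof}
We suppress $\pi$ from the notation and let $\cH$ be its Hilbert space. Let $T$ and $R$ be given by Lemma \ref{lem:abelian} for $\pi|_N$. Then $R\nsub L$, since $\ker(\pi|_N)$ is $L$-invariant. Put
\begin{equation*}
B=C^*_\pi(N),\qquad C=C^*_\pi(R),\qquad Q=N/R.
\end{equation*}
By Lemma \ref{lem:abelian}(b) it is enough to obtain absorption by $C$.

We write $Q$ additively, and let $\alpha_g$ be the automorphism of $Q$ induced by $g\in L$. The group $T=\widehat Q$ acts on $B$ by $\theta$. The spectral subspace of $q=nR$ is $B_q=nC$, and $E_q(b)=\int_T\overline{\chi(q)}\theta_\chi(b)\,d\chi$ is a contractive projection onto it. Every nonzero ideal of $B$ meets $C$ by Lemma \ref{lem:abelian}(a). Since $B$ is irreducible, $Q$ acts topologically transitively on $\widehat C$.

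Each nonzero ideal $J$ of $B$ is irreducible, so its multiplier algebra $\cM(J)$ sits inside $B(\cH)$. These algebras form a directed family. Let $\cM_{\rm loc}$ be the norm closure of their union. It is normalized by $L$, and $\theta$ extends to an action on $\cM_{\rm loc}$, which need not be continuous.

\medskip\noindent
\emph{Step 1. Every $g\in L$ has a positive power in $\cM_{\rm loc}$.}
Applying Lemma \ref{lem:abelian}(a) along the derived series of $L/N$ shows that every nonzero ideal of $C^*_\pi(L)$ meets $B$. So each faithful irreducible representation of $B$ is contained in a faithful irreducible representation of $C^*_\pi(L)$. The latter has finite length over $N$, so the former has a finite $L$-orbit.

Since $B$ is separable and prime, the pure states with faithful GNS representation are comeager in the Polish space of pure states of $B$. Write $w\cdot\psi=\psi(w^*\,\cdot\,w)$. After replacing $g$ by a power, the set of pure states $\psi$ for which $g\cdot\psi$ is equivalent to $\psi$ is nonmeager. We show that $g\in\cM_{\rm loc}$.

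Fix $0<\varepsilon<1$. Equivalent pure states are conjugate by a unitary of $B$. So our nonmeager set is covered by the closed sets $\{\psi:\|(u^*g)\cdot\psi-\psi\|\leq\varepsilon\}$, where $u$ runs through a countable dense set of unitaries of $B$. One of these has interior. An extreme point of a compact convex set has a neighborhood base of open slices. Hence, for some $u$ and some self-adjoint $a\in B$ with $a_+\neq0$, the inequality holds for all pure states with $\psi(a)>0$.

Let $e\in B(\cH)$ be the support projection of $a_+$. For unit vectors $\xi,\eta$, the distance between the vector states of $B$ is $2(1-|\la\xi,\eta\ra|^2)^{1/2}$. Therefore
\begin{equation*}
|\la u^*g\xi,\xi\ra|\geq(1-\varepsilon^2/4)^{1/2}\quad\text{for all unit vectors }\xi\in e\cH.
\end{equation*}
Numerical ranges are convex, so there is one $\lambda\in\T$ for which $\operatorname{Re}\overline\lambda\la u^*g\xi,\xi\ra$ obeys the same lower bound for all such $\xi$. It follows that $\|(g-\lambda u)e\|\leq\varepsilon$.

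Let $J$ be the ideal generated by $a_+$. The Hilbert module $\overline{Ba_+}$ over $\overline{a_+Ba_+}$ has $J$ as its algebra of compact operators. By Kasparov's stabilization theorem there are $z_i\in\overline{Ba_+}$ with $\sum z_iz_i^*=1$ strictly in $\cM(J)$. Then
\begin{equation*}
m=\sum_i(gz_ig\inv)\,\lambda u\,z_i^*
\end{equation*}
converges strictly to a multiplier of the nonzero ideal $J\cap gJg\inv$. Since $z_i^*=ez_i^*$, we have $g-m=\sum(gz_ig\inv)(g-\lambda u)ez_i^*$, which has norm at most $\varepsilon$. This proves Step 1.

\medskip\noindent
\emph{Step 2. Construction of $L_*$.}
For a nonempty open set $W\subseteq\widehat C$ put $Q(W)=\{q\in Q:qW\cap W\neq\emptyset\}$. This set is unchanged when $W$ is translated by $Q$. By topological transitivity, any two of the sets $Q(W)$ contain a third in their intersection. Hence
\begin{equation*}
L_*=\{g\in L: g\in\cM_{\rm loc}\text{ and }\alpha_g\text{ fixes some }Q(W)\text{ pointwise}\}
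\end{equation*}
is a normal subgroup of $L$ containing $N$. Finitely generated solvable torsion groups are finite. So by Step 1, $L_*$ has finite index once we show that each $g\in L$ lying in $\cM_{\rm loc}$ has a positive power in $L_*$.

Fix such a $g$ and put $\Delta(W)=\{\alpha_g(q)-q:q\in Q(W)\}$. We claim that some $\Delta(W)$ is finite. Choose $J$ with $\operatorname{dist}(g,\cM(J))<1/10$, and a positive $y\in J\cap C$ of norm one. There are a finite set $F\subseteq Q$ and $b\in\sum_{q\in F}B_q$ with $\|gy-b\|<1/10$. Let $W=\{\sigma:\|\sigma(y)\|>3/4\}$ and let $q=nR\in Q(W)$. Using a point of $W\cap qW$, we find a contraction $x\in C$ with $\|yxny\|=\|yx(nyn\inv)\|>1/2$. The element $(gy)xn(gy)^*$ lies in $B_{\alpha_g(q)}$ and has norm greater than $1/2$. It is within $1/4$ of $bxnb^*$, so $E_{\alpha_g(q)}(bxnb^*)\neq0$. Thus $\alpha_g(q)-q\in F-F$, proving the claim.

Now choose $W$ so that $\Delta=\Delta(W)$ has the least possible size. Then $\Delta(W')=\Delta$ for every nonempty open $W'\subseteq W$. By transitivity, $\Delta\subseteq\Delta(V)$ for every nonempty open $V$. Since $\alpha_g\Delta=\Delta(gW)$, we get $\alpha_g\Delta=\Delta$.

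The set $\Delta$ is also a subgroup. Given $d_1,d_2\in\Delta$, write $d_1=\alpha_g(q_1)-q_1$ with $q_1\in Q(W)$, and $d_2=\alpha_g(q_2)-q_2$ with $q_2\in Q(W\cap q_1W)$. Then $q_1+q_2\in Q(W)$, so $d_1+d_2\in\Delta$.

Let $j$ be $|\Delta|$ times the order of $\alpha_g$ on $\Delta$. For $q\in Q(W)$ we have
\begin{equation*}
\alpha_g^j(q)-q=(1+\alpha_g+\cdots+\alpha_g^{j-1})(\alpha_g(q)-q)=0.
\end{equation*}
So $g^j\in L_*$.

\medskip\noindent
\emph{Step 3. Absorption.}
Let $g_1,\ldots,g_r\in L_*$. Choose one $W$ such that every $\alpha_{g_i}$ fixes $Q(W)$ pointwise, and one $J$ with $\operatorname{dist}(g_i,\cM(J))<1/20$ for all $i$. Let $C_W$ be the ideal of $C$ with spectrum $W$. The ideal $J\cap C$ is nonzero and $N$-invariant, so there is $y\in J\cap C_W$ with $\|y\|=2$.

Let $g$ be one of the $g_i$, and choose $b\in B$ with $\|gy-b\|<1/10$. For $\chi\in T$ and $x\in B_q$ we have
\begin{equation*}
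\theta_\chi(g)\,x\,\theta_\chi(g)\inv=\chi(\alpha_g(q)-q)\,gxg\inv.
\end{equation*}
Since $C_WB_qC_W=0$ for $q\notin Q(W)$, the unitary $g\inv\theta_\chi(g)$ commutes with the hereditary subalgebra $\overline{C_WBC_W}$. This subalgebra is irreducible on $\overline{C_W\cH}$, so the unitary is a scalar $\lambda(\chi)$ there. Thus $\theta_\chi(gy)=\lambda(\chi)gy$, and $\lambda:T\to\T$ is a homomorphism. It is continuous, because
\begin{equation*}
2|\lambda(\chi)-1|\leq1/5+\|\theta_\chi(b)-b\|
\end{equation*}
shows that it maps a neighborhood of the identity into the arc $|z-1|<1$. So there is $q=nR$ with $\lambda(\chi)=\chi(q)$ for all $\chi$. Integrating gives $\|gy-E_q(b)\|\leq1/10$. With $s=n\inv g$ and $c=n\inv E_q(b)\in C$ we obtain $\|sy-c\|\leq1/10$.
\end{proof}

\section{Main result}\label{sec:main}
\begin{definition}
A normal subgroup $K$ of $G$ is \textbf{controlling} if, whenever $K\leq L\leq G$, every locally closed subset of $\Irr(L)$ whose members have finite length over $K$ is good.
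\end{definition}

Fix a solvable normal subgroup $G_0$ of finite index in $G$. We will show that every term of its derived series is controlling.

\begin{lemma}\label{lem:base}
The trivial subgroup is controlling.
\end{lemma}
\begin{proof}
Since $D$ is type I, the image of a finite direct sum of irreducible representations of $D$ contains a nonzero compact operator. So if all members of $Y$ have finite length over the trivial subgroup, then the image of each irreducible representation of $A(Y)$ contains the compact operators. Thus $A(Y)$ is type I.
\end{proof}

\begin{lemma}\label{lem:virtab}
Let $K$ be controlling, and let $K\leq M\nsub L\leq G$ with $L/M$ finitely generated and virtually abelian. Let $Z\subseteq\Irr(M)$ be an $L$-invariant locally closed set whose members have finite length over $K$. Then $Z^L$ is good.
\end{lemma}
\begin{proof}
Choose $M\leq L_0\nsub L$ of finite index with $L_0/M\cong\Z^k$. We induct on $k$. If $k=0$, then the members of $Z^L$ have finite length over $K$ and we are done. Suppose $k>0$. Let $\Sigma$ be the set of $\pi\in Z^L$ such that the kernels of the components of $\pi|_{L_0}$ are not invariant under the dual action of $\T^k$.

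We claim that $\Sigma$ is tame. Following Lemma \ref{lem:homog}, let $L_0\leq L'\leq L$, and let $\pi'\in\Irr(L')$ be homogeneous over $L_0$ with $\Ind\pi'\in\Sigma$. Then $\pi'\in Z^{L'}$. Apply Lemma \ref{lem:abelian} to $M\nsub L_0$ and a component $\pi_0$ of $\pi'|_{L_0}$. The resulting group $R$ is normal in $L'$ by homogeneity, and $R/M$ is infinite because $T\neq\T^k$.

Let $r_1,\ldots,r_l$ generate $R$ modulo $M$. The unitaries $\pi_0(r_i)$ are trivially absorbed by $C^*_{\pi_0}(R)$, and hence by $C^*_{\pi_0}(M)$. Since $\ker\pi_0=\ker(\pi'|_{L_0})$, there are $y,c_i$ in a fixed countable dense subset of $A_M$ with $\|\pi'(y)\|>1$ and $\|\pi'(r_iy-c_i)\|\leq1/5$. Let $\Pi$ be the direct sum of all members of $\Irr(L')$ in which every $r_iy-c_i$ has norm at most $1/5$. Put
\begin{align*}
W&=\{\sigma\in Z:\sigma\text{ factors through }C^*_\Pi(M),\text{ and }\|(g\sigma)(y)\|>1\text{ for some }g\in L'\},\\
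Z_1&=\{\rho\in W^R:\rho\text{ factors through }C^*_\Pi(R)\}.
\end{align*}
Both sets are $L'$-invariant and locally closed, and $\pi'\in Z_1^{L'}$. Apply Definition \ref{def:S} to $M\leq R\leq L'$ and $\Pi$. Then $S_\sigma=R$ for all $\sigma\in W$. By Lemma \ref{lem:irreducible}, each member of $Z_1$ restricts to a member of $Z$, and so has finite length over $K$. The group $L'/R$ has rank less than $k$, so $Z_1^{L'}$ is good by induction. There are countably many choices of $(L',r_i,y,c_i)$, and the claim follows.

Now let $F$ be an $L$-invariant closed subset of $Z^{L_0}$, and let $F_0$ be the intersection of its $\T^k$-translates. Then $F_0=Z_0^{L_0}$ for an $L$-invariant closed subset $Z_0$ of $Z$. By Lemma \ref{lem:BC} and the case $k=0$, we have $A(F_0^L)=A(Z_0^L)\in\cN$. The set $(F\setminus F_0)^L$ lies in $\Sigma$, so it is good by Lemma \ref{lem:baire}. Hence $A(F^L)\in\cN$.

Taking differences, the same holds for every $L$-invariant locally closed subset of $Z^{L_0}$. Lemma \ref{lem:finite}, applied to $L_0\nsub L$, shows that $Z^L$ is good.
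\end{proof}

In the next lemma the abelian group $N/K$ may have infinite rank, and $L$ may act on it in any way.

\begin{lemma}\label{lem:slices}
Let $K\leq N$ be normal subgroups of $G$, with $K$ controlling and $N/K$ abelian. Let $N\leq L_1\nsub L\leq G$, with $L_1$ solvable and of finite index in $L$. Suppose $s_1,\ldots,s_r$ generate $L_1$ modulo $N$, and let $y,c_1,\ldots,c_r\in A_K$. Then the locally closed set
\begin{equation*}
Y=\{\pi\in\Irr(L):\|\pi(y)\|>1\text{ and }\|\pi(s_iy-c_i)\|\leq1/5\text{ for all }i\}
\end{equation*}
is good.
\end{lemma}
\begin{proof}
Let $\Pi$ be the direct sum of all members of $\Irr(L)$ in which every $s_iy-c_i$ has norm at most $1/5$. Put $A=C^*_\Pi(L)$ and $C=C^*_\Pi(K)$, and suppress $\Pi$ from the notation. For an open set $V\subseteq\widehat C$, let $C_V$ be the corresponding ideal. Let $S_\sigma\leq L_1$ be as in Definition \ref{def:S}, and put
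\begin{equation*}
S=\la K,s_1,\ldots,s_r\ra,\qquad W=\{\sigma\in\widehat C:S\leq S_\sigma\}.
\end{equation*}
The set $W$ is open and contains every $\sigma\in\widehat C$ with $\|\sigma(y)\|>1$. So $A(Y)$ is an ideal of $A$ contained in the ideal generated by $C_W$. By Morita equivalence, it suffices to show that $B=\overline{C_WAC_W}$ is good.

\medskip\noindent
\emph{Step 1. If $\sigma,\sigma'\in W$ lie in the same $L_1$-orbit and $g\in L$, then $g\sigma\in W$ if and only if $g\sigma'\in W$.}
We have $L_1=NS$, and $S$ fixes $\sigma$ by Lemma \ref{lem:irreducible}(a). So $\sigma'=n\sigma$ for some $n\in N$. Since $N/K$ is abelian, $S_{\sigma'}\cap N=n(S_\sigma\cap N)n\inv=S_\sigma\cap N$. Both $S_\sigma$ and $S_{\sigma'}$ contain $S$, so
\begin{equation*}
S_\sigma=(S_\sigma\cap N)S=(S_{\sigma'}\cap N)S=S_{\sigma'}.
\end{equation*}
Hence $S_{g\sigma}=S_{g\sigma'}$, which proves Step 1.

\medskip\noindent
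\emph{Step 2. Subalgebras with finite filtrations.}
The algebra $B$ is the closed span of the spaces $\overline{C_WgC_W}=gC_{W\cap g\inv W}$, $g\in L$. Let $\Phi\subseteq L$ be a finite symmetric set containing the identity and the $s_i$. Let $B_\Phi$ be generated by these spaces for $g\in\Phi$. Since $B$ is the closure of an increasing union of such subalgebras, it suffices to show that $B_\Phi$ is good.

For a word $w=(g_k,\ldots,g_1)$ in $\Phi$, put $\overline w=g_k\cdots g_1$ and
\begin{equation*}
V_w=\{\sigma\in W:g_j\cdots g_1\sigma\in W\text{ for }1\leq j\leq k\}.
\end{equation*}
Then $B_\Phi$ is the closed span of the spaces $\overline wC_{V_w}$. Define the \emph{type} of $\sigma\in\widehat C$ to be
\begin{equation*}
t(\sigma)=\{(hL_1,g)\in L/L_1\times\Phi:\ hL_1\sigma\text{ meets }W\cap g\inv W\}.
\end{equation*}
There are finitely many types, and $t(\sigma)\supseteq t$ is an open condition on $\sigma$. For $g\in L$, the type of $g\sigma$ is obtained from that of $\sigma$ by a permutation of $L/L_1$ depending only on $g$. So the sets $O_m=\{\sigma:|t(\sigma)|\geq m\}$ are open and $L$-invariant.

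By Step 1 and induction on $j$, a point $\sigma\in W$ lies in $V_w$ if and only if $(g_{j-1}\cdots g_1L_1,g_j)\in t(\sigma)$ for all $j$. Thus each set $W_t=\{\sigma\in W:t(\sigma)=t\}$ is either contained in $V_w$ or disjoint from it. In the first case $\overline w$ maps $W_t$ into some $W_{t'}$. If $W_t\neq\emptyset$, the inverse word shows that it maps onto $W_{t'}$.

The ideals $I_m=\overline{B_\Phi C_{O_m}}$ form a finite filtration of $B_\Phi$. An approximate unit of $C_{O_m}$ is one for the ideal $\overline{AC_{O_m}}$, so $I_m=B_\Phi\cap\overline{AC_{O_m}}$. Fix $m$, and let $\dot C$ be the image of $C$ in $\dot A=A/\overline{AC_{O_{m+1}}}$. Its spectrum is $\widehat C\setminus O_{m+1}$, in which the sets $W_t$ with $|t|=m$ are open and disjoint. The algebra $I_m/I_{m+1}\subseteq\dot A$ is the closed span of the spaces $\overline w\dot C_{W_t}$ with $|t|=m$ and $W_t\subseteq V_w$. It is therefore a finite sum of ideals, which are Morita equivalent to the hereditary subalgebras
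\begin{equation*}
B_t=\overline{\operatorname{span}}\{\overline w\dot C_{W_t}:W_t\subseteq V_w,\ \overline wW_t=W_t\}.
\end{equation*}
It remains to show that each $B_t$ is good.

\medskip\noindent
\emph{Step 3. Reduction to a virtually abelian quotient.}
Form a finite graph whose vertices are the nonempty sets $W_t$ with $|t|=m$. For $g\in\Phi$ with $gW_t\subseteq W$, draw an edge labeled $g$ from $W_t$ to $gW_t$. Fix a vertex $W_t$. Let $H\leq L$ be generated by $K$ and the products of labels along closed paths at $W_t$. Then $H$ preserves $W_t$ and contains $S$. The group $H/K$ is finitely generated, since the fundamental group of a finite graph is. Moreover, $B_t$ is the ideal generated by $\dot C_{W_t}$ in the image of $A_H$ in $\dot A$.

Let $M$ be the normal closure of $S$ in $H$. Since $H\cap L_1=(H\cap N)S$, the group $(H\cap L_1)/M$ is abelian. So $H/M$ is finitely generated and virtually abelian. For $\sigma\in W_t$ and $h\in H$ we have $hSh\inv\leq hS_{h\inv\sigma}h\inv=S_\sigma$, and thus $M\leq S_\sigma$. By Lemma \ref{lem:irreducible}, all members of
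\begin{equation*}
Z=\{\rho\in W_t^M:\rho\text{ factors through }C^*_\Pi(M)\}
\end{equation*}
are irreducible on $K$. Lemma \ref{lem:virtab} shows that $Z^H$ is good. The spectrum of $B_t$ is a locally closed subset of $Z^H$, so $B_t$ is good.
\end{proof}

\begin{lemma}\label{lem:step}
Let $K\leq N\leq G_0$ be normal subgroups of $G$ with $N/K$ abelian. If $K$ is controlling, then so is $N$.
\end{lemma}
\begin{proof}
Let $N\leq L\leq G$, and let $Y\subseteq\Irr(L)$ be locally closed with all members of finite length over $N$. Locally closed subsets of $Y$ have the same property, so it suffices to show that $A(Y)=I/J$ lies in $\cN$.

Write $L$ as an increasing union of subgroups $H_j\geq N$ with $H_j/N$ finitely generated. Each irreducible representation of $(I\cap A_{H_j})/(J\cap A_{H_j})$ is contained in the restriction of a member of $Y$, and so has finite length over $N$. We may therefore assume that $L/N$ is finitely generated. By Lemma \ref{lem:baire}, it is enough to show that $Y$ is tame.

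For $\pi\in Y$, the group $L/N$ acts on the finite dimensional algebra $C^*_\pi(N)'$. The closure of the image of $L\cap G_0$ is a compact solvable Lie group. Its identity component is a torus, which fixes a maximal abelian subalgebra pointwise. Hence there is a finite index subgroup $L_1\nsub L$, with $N\leq L_1\leq G_0$, such that the components of $\pi|_{L_1}$ are irreducible on $N$. There are countably many possible $L_1$. We fix one, and show that the set $\Sigma$ of corresponding $\pi\in Y$ is tame.

Following Lemma \ref{lem:homog}, let $L_1\leq L'\leq L$, and let $\pi'\in\Irr(L')$ be homogeneous over $L_1$ with $\pi=\Ind\pi'\in\Sigma$. Let $\pi_1$ be a component of $\pi'|_{L_1}$. Suppose $\rho\in\Irr(L_1)$ has the same kernel as $\pi_1$. Then $\rho$ is contained in the restriction of an irreducible representation $\widetilde\rho$ of $C^*_\pi(L)$. Both $\pi$ and $\widetilde\rho$ lie in $F_{\pi_1}$, so they have the same kernel by Lemma \ref{lem:LP}. Thus $\widetilde\rho\in Y$, and $\rho$ has finite length over $N$.

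So Lemma \ref{lem:descent} applies to $L_1$ and $\pi_1$. Let $L_2$ be the normal core in $L'$ of the resulting subgroup $L_*$. We obtain generators $s_1,\ldots,s_r$ of $L_2$ modulo $N$, and $y,c_i$ in a fixed countable dense subset of $A_K$, with $\|\pi_1(y)\|>1$ and $\|\pi_1(s_iy-c_i)\|<1/5$. The same inequalities hold for $\pi'$ by homogeneity. Hence $\pi'$ lies in the good set that Lemma \ref{lem:slices} attaches to $(L',L_2,s_i,y,c_i)$. There are countably many such sets, so $\Sigma$ is tame.
\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be a countable group whose finitely generated subgroups are virtually solvable, and let $G$ act on a separable type I C*-algebra $D$. Then every subquotient of $D\rtimes G$ satisfies the UCT. In particular, $C^*_\pi(G)$ satisfies the UCT for every unitary representation $\pi$ of $G$.
\end{theorem}
\begin{proof}
Goodness passes to ideals and increasing unions, so we may assume that $D$ is unital and $G$ is virtually solvable. By Lemmas \ref{lem:base} and \ref{lem:step}, every term of the derived series of $G_0$ is controlling, including $G_0$ itself. All members of $\Irr(G)$ have finite length over $G_0$. So $\Irr(G)$ is good.
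\end{proof}

The next form of the theorem includes twisted group algebras, partial crossed products of type I algebras, and all of their quotients. The subspaces need not be independent, and no conditional expectation is assumed.

\begin{corollary}
Let $G$ be as in Theorem \ref{thm:main}. Let $B$ be a separable C*-algebra that is the closed span of closed subspaces $B_g$, $g\in G$, with $B_gB_h\subseteq B_{gh}$ and $B_g^*=B_{g\inv}$. If $B_e$ is type I, then $B$ satisfies the UCT.
\end{corollary}
\begin{proof}
Let $D\subseteq B\otimes\cK(\ell^2G)$ be the closed span of the spaces $B_{gh\inv}\otimes e_{g,h}$. It is generated as an ideal by the type I corners $B_e\otimes e_{g,g}$, so it is type I. The right regular representation of $G$ normalizes $D$, and the resulting covariant pair maps $D\rtimes G$ onto $B\otimes\cK(\ell^2G)$.
\end{proof}

We call a unital C*-algebra \emph{classifiable} if it is simple, separable, nuclear and $\mathcal Z$-stable and satisfies the UCT. Such algebras are determined by their K-theory and traces (see \cite[Section 1]{STW} for the statement and its many contributors).

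\begin{corollary}
Let $G$ be as in Theorem \ref{thm:main} and let $\pi$ be a unitary representation of $G$.
\begin{enumerate}
\item[(a)] If $C^*_\pi(G)$ is simple and infinite dimensional, then it is classifiable if and only if it is $\mathcal Z$-stable, if and only if it has finite nuclear dimension.
\item[(b)] If $\pi$ is the GNS representation of a trace on $G$, then $C^*_\pi(G)$ embeds in a simple AF algebra.
\end{enumerate}
\end{corollary}
\begin{proof}
The algebra is separable and nuclear, and it satisfies the UCT by Theorem \ref{thm:main}. The two regularity conditions in (a) agree for unital, simple, separable, nuclear, infinite dimensional C*-algebras \cite{Wi,CETWW}. For (b), every separable nuclear UCT algebra with a faithful trace embeds in a simple AF algebra \cite{Sc}.
\end{proof}

\begin{remark}
By the recent proof of the Toms--Winter conjecture \cite{EHSSTW}, the conditions in (a) are also equivalent to strict comparison. They hold for the groups shown to have finite nuclear dimension in \cite{EW}. They cannot be dropped: the simple crossed products of Giol and Kerr \cite{GK}, which are not $\mathcal Z$-stable, are quotients of $C^*(\Z^d\wr\Z)$ for suitable $d$.
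\end{remark}

\begin{remark}
We do not know whether Theorem \ref{thm:main} holds for all amenable groups, or even for all (locally finite)-by-cyclic groups. The proof of Lemma \ref{lem:descent} depends on a dual action, for which we have no substitute in those cases.
\end{remark}

\section{A realization theorem for Kirchberg algebras}
We now show that Theorem \ref{thm:main} reaches every UCT Kirchberg algebra. Other dynamical models for these algebras appear in \cite{Wu,DPS2}. The point here is that one solvable group suffices. The method of blowing up an orbit is a familiar one (see for example \cite{DPS1}).

Let $\Lambda=(\Z/2)\wr\Z$ and $\Gamma=\Z^8\wr\Lambda$. The group $\Gamma$ is finitely generated and solvable of derived length three.

\begin{theorem}\label{thm:kirchberg}
A Kirchberg algebra $A$ satisfies the UCT if and only if $A\otimes\cK$ is isomorphic to an ideal of $C^*_\pi(\Gamma)$ for some irreducible unitary representation $\pi$ of $\Gamma$.
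\end{theorem}
\begin{proof}
One direction is Theorem \ref{thm:main}. Suppose that $A$ satisfies the UCT. Choose a compact metrizable space $X$ of dimension at most three with $\widetilde K^*(X)\cong K_*(A)$. To obtain one, realize a free resolution of each $K_i(A)$ by a map between shrinking wedges of circles, and wedge the first mapping cone with the suspension of the second. Fix an embedding $\iota:X\to\T^7$, and let $CX\supseteq X$ be the cone.

The group $\Lambda=\F_2[t,t\inv]\rtimes\Z$ acts on the local field $\Omega=\F_2((t))$ by the maps $\omega\mapsto t^k\omega+p$. The action is minimal, and points outside $\F_2(t)$ have trivial stabilizer. Moreover $C_0(\Omega)\rtimes\Lambda\cong\mathcal O_2\otimes\cK$, by Cuntz's description of this algebra as a crossed product of $M_{2^\infty}\otimes\cK$ \cite{Cu}.

Fix $\omega_0\in\F_2[[t]]\setminus\F_2(t)$. Choose $(x_k)_{k\in\Z}$ in $X$ so that $\{x_k:k\geq l\}$ is dense for every $l$. Define $f:\Omega\setminus\{\omega_0\}\to X$ by $f(\omega)=x_k$, where $k$ is the valuation of $\omega-\omega_0$. Put
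\begin{equation*}
\Omega_2=\{(\omega,z)\in\Omega\times(CX)^\Lambda:z_\lambda=f(\lambda\inv\omega)\text{ whenever }\lambda\inv\omega\neq\omega_0\},\qquad\Omega_1=\Omega_2\cap(\Omega\times X^\Lambda).
\end{equation*}
These are closed invariant sets for the diagonal action, and their projections to $\Omega$ are proper. Over $\Lambda\omega_0$ the fibers are $CX$ and $X$ respectively, and all other fibers are points. Let $B=C_0(\Omega_1)\rtimes\Lambda$.

By the choice of $f$, the one-point fibers are dense in $\Omega_1$. So every nonempty open subset of $\Omega_1$ contains the preimage of a nonempty compact open subset of $\Omega$. Hence the action on $\Omega_1$ is minimal and topologically free. It follows that $B$ is simple, and that each nonzero positive element of $B$ Cuntz dominates a nonzero positive element of $C_0(\Omega_1)$ (see \cite{AS} and \cite[Section 3]{RoS}). The latter in turn Cuntz dominates a nonzero projection of $C_0(\Omega)\subseteq\mathcal O_2\otimes\cK$, which is infinite. So $B$ is a nonunital UCT Kirchberg algebra.

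We compute its K-theory. The fibers of $\Omega_2\to\Omega$ are contractible and $\Omega$ is totally disconnected. By continuity of K-theory, this map induces an isomorphism on K-theory over each clopen subset of $\Omega$. Every finite subgroup of $\F_2[t,t\inv]$ acts freely on $\Omega$ with a clopen fundamental domain, so we also get an isomorphism for the crossed products by that subgroup. Passing to the limit and using the Pimsner--Voiculescu sequence gives $K_*(C_0(\Omega_2)\rtimes\Lambda)\cong K_*(\mathcal O_2)=0$. Since $\Omega_2\setminus\Omega_1\cong\Lambda\times(CX\setminus X)$, there is an extension
\begin{equation*}
0\to C_0(CX\setminus X)\otimes\cK\to C_0(\Omega_2)\rtimes\Lambda\to B\to0.
\end{equation*}
Therefore $K_i(B)\cong K^{i+1}(CX,X)\cong\widetilde K^i(X)$. The Kirchberg--Phillips theorem \cite[Chapter 8]{Ro} gives $B\cong A\otimes\cK$.

Finally, define a continuous map from the one-point compactification $\Omega_1^+$ to $\T^8$ by sending $(\omega,z)$ to $(-1,\iota(z_e))$ if $\omega\in\F_2[[t]]$, and all other points to the identity. Its $\Lambda$-translates separate points. So $\Omega_1^+$ embeds equivariantly in $(\T^8)^\Lambda$, and $C(\Omega_1^+)\rtimes\Lambda$ is a quotient of $C^*(\Gamma)$. This quotient contains $B$ as an ideal, and any irreducible representation of $B$ extends to the required $\pi$.
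\end{proof}

\begin{remark}
Every separable nuclear C*-algebra is KK-equivalent to a Kirchberg algebra \cite[Proposition 8.4.5]{Ro}. So the UCT problem has a positive answer exactly when every stable Kirchberg algebra is a subquotient of $C^*(\Gamma)$.
\end{remark}

\end{document}
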